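\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\spn}{span}

\title{Maximally recoverable codes need more than quasi-polynomial fields in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A code with locality is maximally recoverable (MR) if it corrects every erasure pattern that its local structure permits. Locally recoverable codes of optimal distance can be built over fields of size linear in the length $n$. For MR codes with one parity per local group, the general constructions use far larger fields, while the published lower bounds are at most quadratic in $n$. We prove that linear MR codes can require fields of size $\exp(\exp(c\sqrt{\log n}))$, where $c>0$ is an absolute constant. Thus neither polynomial nor quasi-polynomial fields suffice. The bound holds uniformly in the characteristic, for every number of local parities, and for codes of rate tending to one. The proof shows that the entropy per coordinate of a random projection of the code grows geometrically as fewer coordinates are observed, until it exceeds what the number of MDS codes allows.
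\end{abstract}

\section{Introduction}
An erasure code in a storage system has two tasks. It should repair a single failed node by reading a few others, and it should protect the data when many nodes fail together. Locally recoverable (LRC) codes do this by splitting the coordinates into groups, each with its own parity checks, and adding some global checks. Gopalan, Huang, Simitci and Yekhanin \cite{GHSY} bounded the distance of such codes. Tamo and Barg \cite{TB} attained the bound with a generalization of Reed--Solomon codes over fields of size comparable to the length. As far as distance is concerned, locality therefore costs almost nothing in field size.

Distance accounts for only a small part of the erasure patterns that a code with locality can correct. A code that corrects all of them is called \emph{maximally recoverable} (MR), or partial MDS \cite{CHL,BHH,GHJY}. These codes are the exact analogue of MDS codes in the presence of locality. It is natural to ask whether they too have a counterpart of the Reed--Solomon construction over small fields. Determining their field size is a central problem of the area; see \cite{GGY} and the survey \cite{BG}.

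Suppose that there are $g$ groups of $r+a$ coordinates, $a$ checks in each group, and $h$ global checks. For most parameters the best constructions \cite{MK,CMST,GG} use fields of size
\begin{equation}\label{eq:upper}
\big(O(\max\{g,r+a\})\big)^{\min\{h,r\}}.
\end{equation}
In the other direction, Gopi, Guruswami and Yekhanin \cite{GGY} proved that
\begin{equation}\label{eq:ggy}
q\ge\Big(\frac{g}{h-1}-1\Big)\binom{r+a}{a+1}-4\qquad\text{for } a+2\le h\le g,
\end{equation}
with related bounds in the other ranges. For fixed $a$ these bounds are polynomial in the length $n$, and in the basic case $a=1$ they are at most quadratic. Exponential lower bounds are known for grid topologies, where the groups overlap \cite{KLR}, and there the answer can depend on the characteristic \cite{Kurz}.

In this paper we show that polynomial, and even quasi-polynomial, fields do not suffice for disjoint groups with a single parity each, whichever finite field is chosen.

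The proof rests on a mismatch between points and their differences. The columns of the global checks form point sets, one for each group, and the MR property places the differences of these points in general position. Project the points from a random set of differences. If a projected point has entropy $u$, then the direction determined by two such points has entropy about $(1+\varepsilon)u$ or more. A projection from $w$ directions, in turn, is recorded in the images of about $w$ points. Hence the entropy per point grows by a constant factor whenever the number of observed points shrinks by a factor $(\log q)^{O(1)}$. It can never exceed $(\log q)^{O(1)}$, because there are few MDS codes. So the code has room for only $O(\log\log q)$ such steps.

\vspace*{.05in}
\emph{Overview of the paper:} Section~\ref{sec:prelim} states the main theorem and its geometric form. Section~\ref{sec:count} bounds the number of MDS codes. Section~\ref{sec:dir} proves an inequality for the entropy of directions over an arbitrary finite field. Section~\ref{sec:main} combines the two. Earlier ideas are credited where they are used.

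\vspace*{.05in}
Logarithms are binary, $[n]=\{1,\dots,n\}$, and $\ff=\ff_q$. We put
\[
Q=\lceil\log q\rceil,\qquad \beta=8Q^2 .
\]
Implied constants are absolute, and $q$ is larger than a suitable absolute constant. The span of a vector $y$ is written $[y]$. For an affine subspace $A$ and a point $x$, the affine span of $A\cup\{x\}$ is written $x/A$. An \emph{arc} in $\ff^d$ is a set of vectors any $d$ or fewer of which are linearly independent. For $d\ge2$ an arc has fewer than $q+d$ elements.

\section{Preliminaries on MR codes}\label{sec:prelim}
Let $\mathcal C$ be a linear code of length $n=g(r+a)$ and dimension $k=gr-h$. Its coordinates are divided into $g$ groups, and its restriction to each group is an $[r+a,r]$ MDS code. The code is \emph{maximally recoverable} if it corrects every pattern made of $a$ erasures in each group and $h$ further erasures anywhere.

\begin{theorem}\label{thm:main}
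There are absolute constants $c>0$ and $N_0$ with the following property. If a linear MR code with $a\ge1$ exists over $\ff_q$, and $N=\min\{r,h,\lfloor k/r\rfloor\}\ge N_0$, then
\[
\log q\ \ge\ 2^{c\sqrt{\log N}}.
\]
\end{theorem}

\noindent\emph{Remark:} Fix $a\ge1$ and take $g=h=r$. The rate tends to one and $N\sim\sqrt n$, so $q\ge\exp(\exp(c'\sqrt{\log n}))$. This eventually exceeds $\exp((\log n)^C)$ for every $C$. If $r+a$ is a power of two, LRC codes of optimal distance with the same parameters exist over a field of size less than $2n$ \cite{TB}.

\vspace*{.05in}
A \emph{configuration of type $(N,d)$} consists of points $x_{j,i}\in\ff^d$, with $j\in[N]$ and $0\le i\le N$, that satisfy the following condition. Whenever $S_1,\dots,S_N$ are nonempty sets of indices with $\sum_j(|S_j|-1)\le d$, and $i_j\in S_j$, the vectors
\begin{equation}\label{eq:conf}
x_{j,i}-x_{j,i_j},\qquad j\in[N],\ i\in S_j\setminus\{i_j\},
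\end{equation}
are linearly independent. The points with first index $j$ form the $j$th \emph{group}. The following standard reduction (cf.\ \cite{GHJY,GGY}) is proved in the appendix.

\begin{lemma}\label{lem:conf}
An MR code as in Theorem~\ref{thm:main} gives a configuration of type $(N,d)$ over $\ff_q$ for every $d\le N$.
\end{lemma}

Taking $d=2$ shows that $q\ge N-1$. From now on only $N$ and $q$ matter, and the letters used for the other code parameters are free for reuse.

All our random variables take finitely many values. Besides the chain rule and the inequalities of Fano and Pinsker, we use the following facts and their conditional versions.
\begin{itemize}
\item[(E1)] If weights $p(x)\ge0$ sum to at most $S$ over the range of $X$, then $H(X)\le\E\log(1/p(X))+\log S$.
\item[(E2)] If two distributions on a set of size $2^b$ have total variation distance $\eta$, their entropies differ by at most $\eta b+1$.
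\item[(E3)] If $W$ is a function of $U$ and also a function of $V$, then $H(U,V)\le H(U)+H(V)-H(W)$.
\item[(E4)] For independent random vectors, $H(X+\sum_i t_i)-H(X)\le\sum_i\big(H(X+t_i)-H(X)\big)$ \cite{KV}.
\end{itemize}
We also need the familiar fact that conditioning makes exchangeable variables nearly independent; see, e.g., \cite{RT}.

\begin{lemma}\label{lem:dF}
Let $Z_1,\dots,Z_n$ be exchangeable given $\Omega$, with $H(Z_1)\le b$ and $n\ge m^2b/\eta^2+2m$. There is $v\le m^2b/\eta^2$ such that, given $\Omega$ and $v$ of the variables, the law of $m$ others is within expected total variation distance $\eta$ of the product of its marginals.
\end{lemma}
\begin{IEEEproof}
The numbers $h_v=H(Z_{v+1}\mid\Omega,Z_1,\dots,Z_v)$ are nonincreasing and lie in $[0,b]$. So some multiple $v\le m^2b/\eta^2$ of $m$ has $h_v-h_{v+m}\le\eta^2/m$. The expected divergence from the product law is $\sum_{i=0}^{m-1}(h_v-h_{v+i})\le\eta^2$. Now apply Pinsker's inequality.
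\end{IEEEproof}

\section{Counting MDS codes}\label{sec:count}
In this section we show that an MDS code is described by $Q^{O(1)}$ bits per coordinate, whatever its dimension. Arcs in the plane have been counted by placing them in a few small containers \cite{RW,BR,Nen}. We follow the same plan, with estimates that are polynomial in the dimension.

\subsection{Containers for arcs}
The first lemma develops the random hyperplane argument behind \eqref{eq:ggy}. Put $\tau=2^{-7Q^2}$.

\begin{lemma}\label{lem:plant}
Let $2\le d\le q$. Let $\mu$ be a distribution on $\ff^d\setminus\{0\}$ in which the vectors of probability less than $\tau$ have total mass at least $1/2$. Then, with probability at least $1/2$, a sequence of $64d^3$ independent samples from $\mu$ contains a linearly dependent subfamily of size at most $d$.
\end{lemma}
\begin{IEEEproof}
Let $\mu'\le2\mu$ be $\mu$ conditioned on the vectors of probability less than $\tau$. For a uniformly random linear functional $f$, the quantity $\mu'(\ker f)$ has mean $1/q$. Its variance is at most $2\tau$, because the values of $f$ at two nonproportional vectors are independent. Call $f$ good if $f\ne0$ and $\mu'(\ker f)\ge1/(2q)$. By Chebyshev's inequality at least half of the functionals are good.

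Choose a good $f$ uniformly, and draw $x_1,\dots,x_d$ independently from $\mu'$ conditioned on $\ker f$. These vectors are linearly dependent. For $S\subseteq[d]$, the density of $x_S=(x_i)_{i\in S}$ with respect to $\mu^{S}$ is at most
\begin{equation}\label{eq:density}
2\,(4q)^{|S|}q^{-\operatorname{rank}x_S}.
\end{equation}
Given $f$, each value of $x_i$ has probability at most $4q\tau$. Hence some $Q$ or fewer of the vectors are dependent with probability at most $d^Qq^Q\cdot4q\tau\le1/2$. It follows that for some $j\le d$ the following event has probability at least $1/(2d)$: the vectors $x_1,\dots,x_j$ have rank $j-1$, and any $Q$ or fewer of them are independent.

Let $F$ be the density of $(x_1,\dots,x_j)$, conditioned on this event, with respect to $\mu^j$. On the event, $q^{|S|-\operatorname{rank}x_S}\le2^{|S|}$ for every $S\subseteq[j]$. By \eqref{eq:density}, the marginal densities of $F$ satisfy $F_S\le4d\cdot8^{|S|}$.

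Now take $j$ lists of $M=64d^2$ independent samples from $\mu$. Let $Z$ be the average of $F$ over the $M^j$ ways to pick one vector from each list. Then $\E Z=1$. Sorting pairs of choices by the set $S$ of lists in which they agree, we get
\[
\E Z^2\le1+\sum_{S\ne\emptyset}M^{-|S|}\,\E F_S^2\le1+4d\big((1+8/M)^d-1\big)\le2 .
\]
Thus $Z>0$ with probability at least $1/2$, and $F$ is supported on dependent tuples.
\end{IEEEproof}

\begin{lemma}\label{lem:cont}
Let $2\le d\le q$ and let $Y$ be a random arc in $\ff^d$. There is a random set $D\supseteq Y$, generated from $Y$ with independent randomness, such that $|D|\le2^\beta$ and $H(D)\le(dQ)^{O(1)}$.
\end{lemma}
\begin{IEEEproof}
We first find $D_1$ with $|D_1|\le1/\tau$, $H(D_1)\le(dQ)^{O(1)}$ and $\E|Y\setminus D_1|\le\frac34\E|Y|$. Since $|Y|<2q$, we may condition on $|Y|$ at a cost of $Q+1$ bits. Let $m=64d^3$. If $|Y|\le8m^2$, take $D_1=Y$.

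Otherwise sample $y_1,y_2,\dots$ from $Y$ uniformly with replacement, and apply Lemma~\ref{lem:dF} with $\eta=1/8$. Let $\mu$ be the law of $y_{v+1}$ given $y_1,\dots,y_v$, and let $D_1=\{x:\mu(x)\ge\tau\}$. This set is a function of $v=(dQ)^{O(1)}$ vectors. The next $m$ samples are distinct, and so form an arc, with probability at least $7/8$. Therefore $m$ independent samples from $\mu$ contain a dependent subfamily of size at most $d$ with average probability at most $1/4$. By Lemma~\ref{lem:plant}, $\mu(D_1)>1/2$ with probability at least $1/2$. So $\Pr(y_{v+1}\in D_1)\ge1/4$, as required.

Repeat the construction with $Y\setminus D_1$, and so on, for $3(Q+1)$ rounds. The part of $Y$ left uncovered has expected size at most $1$, and hence entropy at most $Q+1+dQ$. Let $D$ be the union of this part and the sets from all rounds.
\end{IEEEproof}

\subsection{From containers to codes}
The next lemma is a relative of the edge counting used for two-query locally decodable codes \cite{GKST}.

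\begin{lemma}\label{lem:lines}
Let $v$ be a random vector taking at most $2^\beta$ values. Let $u_1,\dots,u_m$, where $m\le2q$, be fixed vectors any $2\beta+2$ or fewer of which are independent. Then
\[
\sum_{l=1}^mH(v\mid v\bmod[u_l])=O(\beta Q).
\]
\end{lemma}
\begin{IEEEproof}
List the values of $v$ in order of decreasing probability. For each value $x$ and each $l$, join $x$ by an edge of color $l$ to the latest earlier value on the line $x+[u_l]$, if there is one. Each color appears at most twice at a vertex.

Put $J=\beta+1$. Suppose that some subgraph has minimum degree above $6J$. From any of its vertices there are walks of length $J$ that realize at least $(2J)^J$ sequences of distinct colors, and so at least $(2J)^J/J!\ge2^J$ sets of colors. Different sets lead to different endpoints, since any $2J$ of the $u_l$ are independent. This contradicts the bound on the number of vertices.

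Consequently the first $i$ vertices span at most $6Ji$ edges, for every $i$. Let $p_l$ be the probability that $v$ is not the first value on its line of color $l$. Summation by parts gives $\sum_lp_l\le6J$. By Fano's inequality and (E1), the $l$th term of our sum is at most $p_l(Q+\log m)+2/m$.
\end{IEEEproof}

\begin{theorem}\label{thm:count}
There is an integer $\kappa=Q^{O(1)}$, $\kappa\ge2$, such that for all $m$ and $d$ there are at most $2^{\kappa m}$ linear $[m,d]$ MDS codes over $\ff$.
\end{theorem}
\begin{IEEEproof}
Let $d_0=2\beta+2$ and $b=m-d$. If $\min\{d,b\}\le d_0$, the trivial bound $q^{db}$ is enough. Otherwise $b\le q$. Let $(I\,|\,A)$ generate a uniformly random $[m,d]$ MDS code. Let $v_1,\dots,v_b$ be the columns of the top $d_0$ rows of $A$. Together with the unit vectors $e_1,\dots,e_{d_0}$ they form an arc in $\ff^{d_0}$. Put
\[
\alpha_j=H\big(v_j\mid v_{<j},\ v_j\bmod[e_{d_0}]\big).
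\]
Reveal the entries of $A$ row by row. Since the rows are exchangeable, $H(A)\le d_0bQ+d\sum_j\alpha_j$. It remains to show that $\sum_j\alpha_j\le Q^{O(1)}$.

The code with columns $e_1,\dots,e_{d_0},v_1,\dots,v_j$ arises from our code by shortening and puncturing. Its law is therefore invariant under permutations of coordinates. The number $\alpha_j$ is the entropy of this code given its puncturing at the last coordinate and its shortening at coordinate $d_0$. Hence $\alpha_j$ is unchanged if $e_{d_0}$ is replaced in its definition by any of the first $d_0+j-1$ columns $u$.

Let $D$ be given by Lemma~\ref{lem:cont} for $\{v_1,\dots,v_b\}$. For each such $u$,
\[
\alpha_j\le I(v_j;D\mid v_{<j})+H\big(v_j\mid v_{<j},D,\ v_j\bmod[u]\big).
\]
By Lemma~\ref{lem:lines}, the average of the last term over $u$ is $O(\beta Q/j)$. Summing over $j$ gives $\sum_j\alpha_j\le H(D)+O(\beta Q^2)$.
\end{IEEEproof}

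\section{The entropy of directions}\label{sec:dir}
Let $X,X'$ be independent copies of a random point. The direction $[X-X']$ may have hardly more entropy than $X$. This happens if $X$ is uniform on an additive subgroup, or on a few lines through a common point. In both examples, projection from a low-dimensional affine subspace removes the entropy of $X$. We show that this is always the explanation. In this section
\[
m=256,\qquad \varepsilon=2^{-15},\qquad \Delta=(4\beta^2)^8 .
\]

\subsection{Sums}
The following lemma is a statement of Freiman--Ruzsa type. Its proof borrows two devices from Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}: minimizing a penalized entropy, and comparing the rows and columns of an array. Its conclusion is much weaker than theirs, but its constants do not depend on the characteristic.

\begin{lemma}\label{lem:sum}
Let $t$ be a random vector taking at most $2^\beta$ values, and let $t_1,\dots,t_m$ be independent copies of it. There are a random variable $L$, jointly distributed with $t$, and a linear subspace $Z$ of dimension at most $\Delta$, such that
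\[
I(t;L)\le\tfrac2m H(t_1+\dots+t_m)+1,\qquad H(t\bmod Z\mid L)\le2 .
\]
\end{lemma}
\begin{IEEEproof}
For any $L$, let $s_j(L)=H(t_1+\dots+t_j\mid L_1,\dots,L_j)$, where the pairs $(t_i,L_i)$ are independent copies of $(t,L)$. Put $\xi=1/(2\beta)$. Choose $L$ for which
\[
\tfrac m2I(t;L)+s_m(L)
\]
is within $\xi$ of its infimum. Comparison with a constant $L$ gives the first claim. Write $s_j=s_j(L)$ and $s_0=0$.

Regard $L^{(j)}=(L_1,\dots,L_j,\ t_1+\dots+t_j)$ as a variable attached to $t_j$. It satisfies $I(t_j;L^{(j)})=I(t;L)+s_j-s_{j-1}$. By the choice of $L$,
\begin{equation}\label{eq:min}
s_m-s_m(L^{(j)})\le\tfrac m2(s_j-s_{j-1})+\xi .
\end{equation}
Take an $m\times\ell$ array of independent copies $(t_{ij},L_{ij})$, and condition on all the $L_{ij}$. The $\ell$ column sums have joint entropy $\ell s_m$. The row sums determine the total sum, so given the row sums this entropy is at most $\ell s_m-s_{m\ell}$. On the other hand, reveal the column sums from right to left, and at column $j$ condition also on all entries to its right. The row sums then amount to the partial row sums up to column $j$. So the same conditional entropy is at least $\sum_{j\le\ell}s_m(L^{(j)})$. Together with \eqref{eq:min} this gives
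\[
s_{m\ell}\le\tfrac m2s_\ell+\ell\xi\qquad\text{for every }\ell .
\]
By induction, $s_{m^i}/m^i\le\beta2^{-i}+\xi$. Choose $i$ with $2\beta^2\le2^i<4\beta^2$, and put $\ell=m^i$. Then $\ell\le\Delta$ and $s_\ell\le\ell/\beta$.

Take $\ell$ independent triples $(t_j,t_j',L_j)$ in which $t_j$ and $t_j'$ are conditionally independent copies of $t$ given $L_j$. Select one of $t_j,t_j'$ by a fair coin, for each $j$. Given all the triples, the sum of the selected vectors has entropy at least the rank of the differences $t_j-t_j'$. So the expected rank is at most $s_\ell\le\ell/\beta$. Hence some difference lies outside the span of the earlier ones with probability at most $1/\beta$. Fixing a suitable value $Z$ of that span, we obtain $\Pr(t-t'\notin Z)\le1/\beta$. By Fano's inequality,
$H(t\bmod Z\mid L)=H(t\bmod Z\mid L,t')\le2$.
\end{IEEEproof}

\subsection{Directions}
\begin{theorem}\label{thm:dir}
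Let $X$ be a random point of a vector space over $\ff$, taking at most $2^\beta$ values. Suppose that $m+1$ independent copies of $X$ are affinely independent with probability at least $1-1/\beta$. Let $\theta$ be the minimum of $H(X/A)$ over nonempty affine subspaces $A$ of dimension at most $\Delta$. Then, for an independent copy $X'$,
\[
H([X-X'])\ge(1+\varepsilon)\theta-1 .
\]
\end{theorem}

The proof passes to the group of \emph{homotheties} $y\mapsto\lambda y+t$, where $\lambda\ne0$ is called the ratio. The use of affine groups for problems of this kind goes back to Elekes \cite{El}. Step 3 adapts the entropic Ruzsa triangle inequality \cite{Tao}.

\begin{IEEEproof}
By the definition of $\theta$, we have $H([X-o])\ge\theta$ for every point $o$, and $H(X\bmod Z)\ge\theta$ whenever $\dim Z\le\Delta$. Put
\[
\delta=H([X-X'])-\theta\ge0,\qquad d=m\delta+2\theta/m+7 .
\]
We prove that $\theta\le44d$. With $m=256$ this gives $\delta\ge\varepsilon\theta-1$.

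\emph{Step 1: a random homothety.} Let $X,X_1,\dots,X_m$ be independent copies, and let $G=([X_i-X_1])_{2\le i\le m}$. Fix a generator for every one-dimensional subspace, and let $e_i$ be the generator of $[X_i-X_1]$. Write $X_2-X_1=\lambda e_2$, with $\lambda=1$ if $X_2=X_1$. Put $t=X_1$, $g(y)=\lambda y+t$, and $Y=g^{-1}X$. We claim that
\begin{equation}\label{eq:gY}
H(g\mid G)\ge\theta-d,\qquad H(Y\mid G)\le\theta+d .
\end{equation}
The entries of $G$ are independent given $X_1$. So $I(X_1;G)\le(m-1)\delta$, which gives the first inequality.

Let $\mathcal E$ be the event that the $m+1$ points are affinely independent. On $\mathcal E$, the vector $Y$ is determined by $e_2$ and the two directions $[Y]=[X-X_1]$ and $[Y-e_2]=[X-X_2]$. Let $\Pi_i=[X-X_i]+[X_i-X_1]$. Since $Y$ takes at most $2^{3\beta}$ values, Fano's inequality gives
\begin{equation}\label{eq:Y}
H(Y\mid G)\le\theta+\delta+H([X-X_1]\mid\Pi_2,G)+4 .
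\end{equation}
Choose a complement of $\spn(e_2,\dots,e_m)$ as a function of $G$. On $\mathcal E$, the line $[X-X_1]$ has a unique generator $e+\sum_i\xi_ie_i$ in which $e$ is one of the fixed generators and lies in the complement. The plane $\Pi_i$ determines $e$ and every $\xi_l$ with $l\ne i$. By the chain rule,
\[
\sum_{i=2}^mH([X-X_1]\mid\Pi_i,G,\mathcal E)\le H([X-X_1]\mid G,\mathcal E).
\]
The terms on the left are equal by symmetry. Allowing for the complement of $\mathcal E$, we get $H([X-X_1]\mid\Pi_2,G)\le(\theta+\delta)/(m-1)+3$. With \eqref{eq:Y} this proves \eqref{eq:gY}.

In the rest of the proof everything is conditioned on $G$. The points $X,X'$ are independent of all other variables. Note that $\theta\le H(X)\le H(Y)\le\theta+d$.

\emph{Step 2: the ratio almost determines $g$.} We have $H(X-t\mid\lambda)=H(Y\mid\lambda)\le H(X)+d$. By (E4), copies of $t$ that are independent given $\lambda$ satisfy $H(t_1+\dots+t_m\mid\lambda)\le\theta+(m+1)d$. Apply Lemma~\ref{lem:sum} for each value of $(G,\lambda)$. It gives $L$ and $Z$ with
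\[
I(t;L\mid\lambda)\le2\theta/m+3d+1,\qquad H(t\bmod Z\mid\lambda,L)\le2 .
\]
Given $\lambda$, $L$ and $t\bmod Z$, the vector $X-t$ determines $X\bmod Z$, and together with $X$ it determines $t$. Therefore
\[
\theta+d\ge H(X-t\mid\lambda,L,t\bmod Z)\ge\theta+H(t\mid\lambda)-I(t;L\mid\lambda)-2 .
\]
Using \eqref{eq:gY}, we conclude that
\begin{equation}\label{eq:ratio}
H(t\mid\lambda)\le5d,\qquad H(\lambda)\ge\theta-6d .
\end{equation}

\emph{Step 3: quotients have small entropy.} Let $g',g''$ each have the law of $g$, with an arbitrary joint law, and let $f=g'^{-1}g''$. We claim that
\begin{equation}\label{eq:quot}
H(f)\le\theta+5d .
\end{equation}
Let $\Xi$ consist of the two pairs $(g'^{-1}X,g'^{-1}X')$ and $(g''^{-1}X,g''^{-1}X')$. Each pair determines $[X-X']$, so $H(\Xi)\le4(\theta+d)-\theta$ by (E3). The homothety $f$ maps the second pair to the first. Thus $\Xi$ determines $f$ unless $X=X'$, and $H(f\mid\Xi)\le5$ by Fano's inequality. Finally, $H(\Xi\mid f)\ge H(\Xi\mid g',g'')\ge2\theta$. The identity $H(f)=H(\Xi)+H(f\mid\Xi)-H(\Xi\mid f)$ now gives \eqref{eq:quot}.

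\emph{Step 4: a common center.} Let $g_0,g_1$ be independent copies of $g$, and put $f=g_0^{-1}g_1$. Let $(g_2,g_3)$ be a conditionally independent copy of $(g_0,g_1)$ given $f$. Denote the ratio of $g_i$ by $\lambda_i$. By \eqref{eq:gY} and \eqref{eq:quot}, $I(g_i;f)=H(f)-H(g)\le6d$. Hence $I(g_0;g_2)\le6d$ and $I(g_1;g_3)\le6d$.

Put $u=g_0^{-1}g_2$ and $u'=g_1^{-1}g_3$. Then $fu'=uf$, so $u$ and $u'$ have the same ratio $\sigma=\lambda_2/\lambda_0=\lambda_3/\lambda_1$. By \eqref{eq:ratio}, $H(\sigma)\ge H(\lambda_2\mid g_0)\ge\theta-12d$. By (E3) and \eqref{eq:quot}, $H(u,u')\le\theta+22d$.

Let $\Lambda=(g_0,u,u')$. The four homotheties have joint entropy $4H(g)-H(f)$, and they are determined by $\Lambda$ and $g_1$. So
\[
H(g_1\mid\Lambda)\ge3H(g)-H(f)-H(u,u')\ge\theta-30d,
\]
and \eqref{eq:ratio} gives $H(\lambda_1\mid\Lambda)\ge\theta-35d$.

The values of $\Lambda$ with $\sigma=1$ contribute at most $7d$ to this conditional entropy. To see this, let $p$ be the law of $\lambda$, and put $\phi=1_{\{\lambda_1=\lambda_3\}}\log(1/p(\lambda_1))$. By (E1) the contribution is at most $\E\phi$. Under the product law $p\otimes p$, the mean of $2^\phi$ is at most $2$. Jensen's inequality then gives $\E\phi\le I(\lambda_1;\lambda_3)+1\le7d$.

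Now fix a value $\Lambda_0$ of $\Lambda$ with $\sigma\ne1$. Then $u$ and $u'$ have unique fixed points $z$ and $z'$, and $fu'=uf$ forces $f(z')=z$. With $o=g_0(z)$ we have $g_1(z')=o$, that is,
\[
g_1^{-1}X=z'+(X-o)/\lambda_1 .
\]
This vector determines $[X-o]$. Together with $X$ it determines $\lambda_1$ unless $X=o$, an event of probability at most $\beta^{-1/2}\le1/2$. So its conditional entropy is at least $\theta+\frac12H(\lambda_1\mid\Lambda=\Lambda_0)$. For the remaining values of $\Lambda$ it is at least $H(X)\ge\theta$. Averaging,
\[
\theta+d\ge H(g_1^{-1}X\mid\Lambda)\ge\theta+\tfrac12(\theta-42d).
\]
Thus $\theta\le44d$.
\end{IEEEproof}

\section{The lower bound}\label{sec:main}
\subsection{The entropy profile of a configuration}
With $\kappa$, $\varepsilon$ and $\Delta$ as above, put
\[
J=\lceil\log_{1+\varepsilon/4}\kappa\rceil,\quad s_*=J\Delta,\quad e=\kappa(s_*+2),\quad M=eQ,\quad \rho=8\kappa\beta M,\quad B=\rho^{C_0},
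\]
where $C_0$ is a sufficiently large absolute integer. All these numbers are $Q^{O(1)}$, and $J=O(\log Q)$. Let $d=\lfloor N^{\varepsilon/16}\rfloor$. We assume that
\begin{equation}\label{eq:assume}
B^J\le d
\end{equation}
and derive a contradiction. Every quantity $\rho^{O(1)}$ that occurs below is then at most $B\le N^{1/16}$.

Take a configuration of type $(N,d)$. Relabel its groups, and the points within each group, by independent uniformly random permutations. Put
\[
X_{j,i}=x_{j,i}-x_{j,0}\quad(i\in[N]),\qquad y_j=x_{j,1}-x_{j,2},\qquad U=\spn(y_1,\dots,y_{d-\rho}).
\]
Call the groups with $j>d-\rho$ \emph{free}. Modulo $U$, they satisfy the independence condition \eqref{eq:conf} in dimension $\rho$. In particular, all their vectors $X_{j,i}$ together form an arc there.

A \emph{view of defect $s$} is a random linear map $\psi:\ff^d\to\ff^\rho$ of rank at least $\rho-s$ whose kernel contains $U$. It may depend on the random labeling in any way. Define
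\[
\Phi(s,b)=\frac1b\inf_\psi H(\psi X_{j,1},\dots,\psi X_{j,b}),
\]
where $\psi$ ranges over the views of defect $s$ and $j$ is a free group. By symmetry the choice of $j$ does not matter.

\begin{lemma}\label{lem:range}
If $0\le s\le s_*$ and $B\le b\le N/2$, then $\frac14\log N\le\Phi(s,b)\le\kappa$.
\end{lemma}
\begin{IEEEproof}
For the upper bound, let $\psi$ map $X_{j,1},\dots,X_{j,\rho}$ to the unit vectors. The $b$ images form the systematic generator matrix of an MDS code, and Theorem~\ref{thm:count} applies.

For the lower bound, condition on the whole labeling except the order of the points $x_{j,1},\dots,x_{j,N}$. The choice of the first $b$ of them has entropy at least $b\log(N/2)$. Their images, together with the identities of the first $\rho$ points, determine $\psi$. Since $\psi\ne0$, each of its level sets contains at most $\rho$ points of the group. So the images have entropy at least $b\log(N/2)-\rho\log N-b\log\rho\ge\frac b4\log N$.
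\end{IEEEproof}

\subsection{From points to directions}
\begin{proposition}\label{prop:pairs}
Let $s+\Delta\le s_*$ and $B\le b\le N/2$. Let $\pi$ be a view of defect $0$. Let $\Omega$ be a random variable with $H(\Omega)\le b$ that determines a subspace $Z_0\subseteq\ff^\rho$ of dimension at most $s$. Suppose that $(\pi,\Omega)$ is generated from the labeled groups $j\le N/2$ with independent randomness. Then there are an index $j>N/2$ and a variable $\Omega^+$ determining $\Omega$ such that $\omega=[\pi y_j\bmod Z_0]$ takes at most $2^{2\beta}$ values given $\Omega^+$, and
\[
H(\omega\mid\Omega^+)\ge(1+\varepsilon)\,\Phi(s+\Delta,b)-O(1).
\]
\end{proposition}
\begin{IEEEproof}
Among the groups $j>N/2$, designate $\kappa$ \emph{test} groups and one further \emph{reference} group. Add to $\Omega$ the first $\rho+M$ vectors $\pi X_{j,i}$ of the reference group. Add also the set $D$ that Lemma~\ref{lem:cont} gives for the arc of all vectors $\pi X_{j,i}$ of the test groups. None of this depends on the order of the points $1,\dots,N$ in the test groups. So the $\kappa$-tuples $(\pi X_{j,i})_{j\text{ test}}$, $i\in[N]$, are conditionally exchangeable.

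Apply Lemma~\ref{lem:dF} to them with $\eta=1/(2\beta^2)$, and form $\Omega^+$ by adding the last $v=\rho^{O(1)}$ tuples. Then
\[
H(\Omega^+)\le b+\rho^{O(1)}\le2b .
\]
Given $\Omega^+$, the first $\kappa M$ tuples are within expected distance $\eta$ of being independent and identically distributed.

For a test group $j$, let $\nu_j$ be the law of $\pi X_{j,1}$ given $\Omega^+$. It is supported on $D$. Consider the affine subspaces of dimension at most $\dim Z_0+\Delta$ whose direction space contains $Z_0$. As a function of $\Omega^+$, choose one of them, $A_j$, that minimizes
\[
\theta_j=H(X/A_j),\qquad X\sim\nu_j .
\]
Write $A_j=o_j+Z_j$, and let $\gamma_j=H(X\bmod Z_j)$ for $X\sim\nu_j$. We prove that
\begin{gather}
\E\gamma_j\ge\Phi(s+\Delta,b)-2,\label{eq:i}\\
H([\pi y_j\bmod Z_0]\mid\Omega^+)\ge(1+\varepsilon)\E\theta_j-O(1),\label{eq:ii}\\
\frac1\kappa\sum_{j\text{ test}}\E(\gamma_j-\theta_j)\le5 .\label{eq:iii}
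\end{gather}
These give the proposition for some test group, since $\pi y_j\in D-D$.

\emph{Proof of \eqref{eq:i}.} Compose $\pi$ with a linear map $\ff^\rho\to\ff^\rho$ that has kernel $Z_j$ and is determined by $\Omega^+$. The result is a view of defect $s+\Delta$. Under it, the first $b$ vectors of group $j$ have entropy at most $H(\Omega^+)+b\,\E\gamma_j$.

\emph{Proof of \eqref{eq:ii}.} A proper affine subspace of $\ff^\rho$ contains at most $\rho$ of the points $\pi X_{j,i}$, $i\in[N]$. So the first $257$ of them are affinely independent modulo $Z_0$, except with probability $O(\rho/N)\le\eta$. For independent samples from $\nu_j$, the average probability of failure is therefore at most $2\eta$. By Markov's inequality, Theorem~\ref{thm:dir} applies to $\nu_j$ modulo $Z_0$ with probability at least $1-1/\beta$. Since $\theta_j\le\beta$, the other values of $\Omega^+$ cost $O(1)$. By (E2), replacing two independent samples with $\pi X_{j,1},\pi X_{j,2}$ costs another $O(1)$.

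\emph{Proof of \eqref{eq:iii}.} The difference $\gamma_j-\theta_j$ measures the freedom to rescale a point about $A_j$. We show that too much of this freedom would produce too many MDS codes.

Split $[\kappa M]$ into blocks of size $M$, one for each test group. Let $P_{j,1},\dots,P_{j,M}$ be the vectors $\pi X_{j,i}$ with $i$ in the block of group $j$. Given $\Omega^+$, their joint law is within expected distance $\eta$ of $\bigotimes_j\nu_j^M$. Let $R$ consist of the first $\rho-\kappa(M-1)-e$ reference vectors, and let $K$ consist of the next $e+M$. Let $V_0$ be the linear span of $R$ and all the $A_j$. By the choice of $e$, we have $\dim V_0\le\rho-\kappa M$.

Let $\mathcal W$ be the code formed by the restrictions to $K$ of those linear functionals that vanish on $R$ and are constant on each set $\{P_{j,1},\dots,P_{j,M}\}$. Consider the following conditions.
\begin{itemize}
\item[(a)] $\mathcal W$ is an $[e+M,e]$ MDS code.
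\item[(b)] For each $j$, the vectors of $R$ and $K$ and the $P_{l,i}$ with $l\ne j$ span $\ff^\rho$.
\item[(c)] The $\kappa M$ vectors $P_{j,i}$ are linearly independent modulo $V_0$.
\end{itemize}
For the actual points, (a) and (b) follow from \eqref{eq:conf}. For (c), each successive point has to avoid a proper subspace, which contains fewer than $\rho$ of its at least $N/2$ equally likely choices. So (c) fails with probability at most $2\kappa M\rho/N\le\eta$. From now on we draw the $P_{j,i}$ from $\bigotimes_j\nu_j^M$. Then (a)--(c) hold with probability at least $1-2\eta$.

Let $\Gamma=(P_{j,i}/A_j)_{j,i}$. If $P_{j,i}\notin A_j$, choose a vector $u_{j,i}$ with $P_{j,i}/A_j=A_j+[u_{j,i}]$, as a function of $\Gamma$ and $\Omega^+$. Then $P_{j,i}\in A_j+\lambda_{j,i}u_{j,i}$ for a unique $\lambda_{j,i}\ne0$. If $P_{j,i}\in A_j$, put $\lambda_{j,i}=0$. The pair $(P_{j,i}/A_j,\lambda_{j,i})$ carries the same information as $P_{j,i}\bmod Z_j$. Therefore
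\begin{equation}\label{eq:scal}
H\big((\lambda_{j,i})\mid\Gamma,\Omega^+\big)=M\sum_j\E(\gamma_j-\theta_j).
\end{equation}

Suppose that (a)--(c) hold, and fix $j$. Let $\mathcal U_j$ be the space of functionals that vanish on $V_0$ and on all $u_{l,i}$ with $l\ne j$. It is determined by $\Gamma$ and $\Omega^+$. By (b), restriction to $K$ is injective on $\mathcal U_j$. By (c), some $f\in\mathcal U_j$ has $f(u_{j,i})=1/\lambda_{j,i}$ for all $i$. This functional equals $1$ on the points of group $j$ and $0$ on the points of the other test groups, so $f|_K\in\mathcal W$. Thus, once $\mathcal W$ is known, there are at most $q^e$ possibilities for $(\lambda_{j,i})_i$.

By Theorem~\ref{thm:count}, the entropy in \eqref{eq:scal} is at most
\[
1+\kappa(e+M)+\kappa eQ+2\eta\kappa MQ\le5\kappa M .
\]
This proves \eqref{eq:iii}.
\end{IEEEproof}

\subsection{From directions back to points}
We need to know that a given vector is rarely a long combination of random elements of an arc.

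\begin{lemma}\label{lem:sparse}
Let $t\ge\rho$, let $Y$ be an arc of $3t$ vectors in $\ff^{t+\rho}$, and let $T$ be a uniformly random $t$-subset of $Y$. A fixed vector $z$ is a combination of $T$ with at least $\rho/2$ nonzero coefficients with probability at most $2^{-\rho/2}$.
\end{lemma}
\begin{IEEEproof}
Put $k=\rho/2$. From each such $T$, delete a fixed choice of $k$ vectors of the support of $z$. Then insert any $k$ vectors of $Y\setminus T$, which can be done in $\binom{2t}k$ ways. If $T_1$ and $T_2$ lead to the same set, then $|T_1\cup T_2|\le t+\rho$, so $z$ has the same support in both. Hence the resulting set and the inserted vectors determine $T$, and each set arises at most $\binom tk$ times. The probability is therefore at most $\binom tk/\binom{2t}k\le2^{-k}$.
\end{IEEEproof}

\begin{proposition}\label{prop:step}
If $s+\Delta\le s_*$ and $B\le w\le d$, then
\[
\Phi(s,w)\ge(1+\varepsilon/4)\,\Phi(s+\Delta,Bw).
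\]
\end{proposition}
\begin{IEEEproof}
Put $u=\Phi(s+\Delta,Bw)$ and $t=w-\rho$. The vectors $X_{d,1},\dots,X_{d,w}$ of the free group $d$ form a basis modulo $\spn(y_1,\dots,y_{d-w})$. For $j>d-w$ with $j\ne d$, let $\bar y_j\in\ff^w$ be the coordinate vector of $y_j$ in this basis. These vectors are exchangeable, and together with the unit vectors they form an arc. Write
\[
T=(z_1,\dots,z_t)=(\bar y_{d-w+1},\dots,\bar y_{d-\rho}).
\]

Let $\psi$ be a view of defect $s$. The images $\psi X_{d,1},\dots,\psi X_{d,w}$ determine the kernel $V\subseteq\ff^w$ of the induced map. This kernel contains $T$ and has dimension at most $t+s$. It suffices to prove that
\[
H(V)\ge(1+\varepsilon/4)uw .
\]
Only the law of $V$ matters here. We may therefore resample $V$ from its conditional law given the \emph{unordered} set $T$, using independent randomness.

\emph{Step 1: a small set of likely values.} Let $h_v$ be the entropy of one of the $\bar y_j$ given $v$ others. It is nonincreasing in $v$, and $\sum_{i<v}h_i\le\kappa(w+v)$ by Theorem~\ref{thm:count}. So $h_w\le2\kappa$. Put $\delta=\beta^{-2}$. There is $v$ with $w\le v\le2\kappa\beta^2w$ and $h_v-h_{v+w}\le\delta$.

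Let $C=(\bar y_{d+1},\dots,\bar y_{d+v})$, and let $\mu$ be the common law of the other $\bar y_j$ given $C$. For $i\in[t]$ and $j>N/2$ we have
\begin{equation}\label{eq:info}
I(z_i;z_{<i}\mid C)\le\delta,\qquad I(\bar y_j;T\mid C)\le\delta .
\end{equation}
Let $P=\{x:\mu(x)\ge2^{-2\kappa\beta}\}$. Then $|P|\le2^{2\kappa\beta}$, and $\Pr(z_i\notin P)\le1/\beta$ by Markov's inequality.

Choose at most $s$ vectors of $V\cap P$ whose span $Z$ satisfies
\[
V\cap P\subseteq\spn(T)\oplus Z .
\]
Make this choice as a function of $C$, $V$ and the unordered set $T$. Then $H(Z\mid C)\le s_*(2\kappa\beta+1)$. For $i\in[t]$, let $E_i$ be the set of vectors in $P\cap(\spn(T)\oplus Z)$ that have a nonzero coefficient at $z_i$. For any set $E$ put
\[
\ell(E)=\min\{\log(1/\mu(E)),\ 2\beta\}.
\]
By symmetry, $\bar\ell=\E\,\ell(E_i)$ does not depend on $i$.

\emph{Step 2: we show that}
\begin{equation}\label{eq:HV}
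H(V)\ge t\big(\bar\ell-\log(t+1)-4\big).
\end{equation}
Let $T'=(z_1',\dots,z_t')$ be a conditionally independent copy of $T$ given $(C,V)$. Then
\[
H(V)\ge I(T';V\mid C)\ge I(T';T,Z\mid C),\qquad H(T'\mid C)\ge t(h_v-\delta).
\]
The vectors $z_l'$ that lie in $P$ are independent and belong to $\spn(T)\oplus Z$. If there are $n'$ of them, the matrix of their coefficients at $z_1,\dots,z_t$ has rank at least $n'-s$. A nonzero term in a nonzero minor gives an injection $l\mapsto i(l)$, defined on at least $n'-s$ indices, with $z_l'\in E_{i(l)}$.

This partial injection is described by $t\log(t+1)$ bits. Given it, apply (E1) to each $z'_l$. Use $\mu$ conditioned on $E_{i(l)}$ when $i(l)$ is defined, and $\mu$ itself otherwise. This gives
\[
H(T'\mid C,T,Z)\le t\log(t+1)+th_v-\E\sum_l\ell(E_{i(l)}).
\]
On average, at most $t/\beta+s$ indices $i$ are missed by the injection. Each contributes at most $2\beta$ to $\sum_i\ell(E_i)$. So the last expectation is at least $t\bar\ell-3t$, and \eqref{eq:HV} follows.

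\emph{Step 3: passing to an initial segment of $T$.} Put $U_i=\spn(Z,z_1,\dots,z_{i-1})$ and
\[
F_i(y)=\{x:\ U_i+[x]=U_i+[y]\}.
\]
Call $i$ \emph{late} if $t-i\le t/(\rho\beta)$. We claim that for late $i$,
\begin{equation}\label{eq:late}
\bar\ell\ge\E\,\ell(F_i(z_i))-7 .
\end{equation}
The component in $\spn(T)$ of a vector of $E_i$ is a combination of at most $s+1$ vectors of $P$. There are at most $(q|P|)^{s+1}$ such combinations, and they are determined by $C$. Given $C$ and the unordered set formed by $T$ and $2t$ further vectors $\bar y_j$ outside $C$, the set $T$ is a uniform $t$-subset. By Lemma~\ref{lem:sparse}, except with probability
\[
2^{(s_*+1)(2\kappa\beta+Q)-\rho/2}\le1/\beta,
\]
each of these combinations that lies in $\spn(T)$ involves fewer than $\rho/2$ elements of $T$.

Suppose that this is so. Condition on $C$, $Z$, the unordered set $T$, and $z_i$. This fixes $E_i$ and leaves the other elements of $T$ in uniformly random order. A given $x\in E_i$ involves some $z_l$ with $l>i$ with probability at most $\frac\rho2\cdot\frac{t-i}{t-1}\le1/\beta$. If it involves none, then $x\in F_i(z_i)$. By Markov's inequality, $\mu(F_i(z_i))\ge\mu(E_i)/2$ with probability at least $1-2/\beta$. Since $0\le\ell\le2\beta$, we obtain \eqref{eq:late}.

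\emph{Step 4: comparison with a fresh direction.} Let $\pi$ be the coordinate map $\ff^d\to\ff^w$, followed by a surjection onto $\ff^\rho$ that has kernel $\spn(T)$ and is determined by $T$. This is a view of defect $0$. Let $Z_0$ be the image of $Z$ under the surjection, and let $\Omega=(C,T,Z)$. By Theorem~\ref{thm:count},
\[
H(\Omega)\le\kappa(w+v+t)+H(Z\mid C)\le Bw .
\]
Only groups with index at most $d+v\le N/2$ enter $(\pi,\Omega)$. So Proposition~\ref{prop:pairs} applies with $b=Bw$. Let $j$, $\Omega^+$ and $\omega$ be as in its conclusion.

By the chain rule, some late $i$ satisfies
\[
I(z_i;Z\mid C,z_{<i})\le\rho\beta H(Z\mid C)/t\le\delta .
\]
With \eqref{eq:info} this gives $I(z_i;U_i\mid C)\le2\delta$. Since $Z$ is generated from $(C,T)$ with independent randomness, \eqref{eq:info} also gives $I(\bar y_j;U_i\mid C)\le\delta$. Both $z_i$ and $\bar y_j$ have law $\mu$ given $C$. By Pinsker's inequality, the laws of $(C,U_i,z_i)$ and $(C,U_i,\bar y_j)$ are at total variation distance $O(1/\beta)$. Therefore
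\begin{equation}\label{eq:swap}
\E\,\ell(F_i(z_i))\ge\E\,\ell(F_i(\bar y_j))-O(1).
\end{equation}

Given $\Omega$, the direction $\omega$ is a function of the subspace $U_i+[\bar y_j]$, because $U_i\subseteq\spn(T)+Z$. Let $p$ be the law that $\omega$ would have if $\bar y_j$ were drawn from $\mu$, with $\Omega$ held fixed. Then $\mu(F_i(\bar y_j))\le p(\omega)$, so
\[
\ell(F_i(\bar y_j))\ge-\log\max\{p(\omega),2^{-2\beta}\}.
\]
Given $\Omega^+$, the weights $\max\{p(\omega),2^{-2\beta}\}$ sum to at most $2$ over the range of $\omega$. By (E1) and Proposition~\ref{prop:pairs},
\begin{equation}\label{eq:fresh}
\E\,\ell(F_i(\bar y_j))\ge H(\omega\mid\Omega^+)-1\ge(1+\varepsilon)u-O(1).
\end{equation}

Combining \eqref{eq:HV}--\eqref{eq:fresh}, we find that
\[
H(V)\ge t\big((1+\varepsilon)u-\log(t+1)-O(1)\big).
\]
By Lemma~\ref{lem:range}, $u\ge\frac14\log N$. Hence $\log(t+1)\le\log d\le\varepsilon u/4$, and the $O(1)$ term is at most $\varepsilon u/4$ for $N\ge N_0$. Also $t\ge(1-\varepsilon/8)w$. Thus
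\[
H(V)\ge(1-\varepsilon/8)(1+\varepsilon/2)uw\ge(1+\varepsilon/4)uw .
\]
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:main}}
Under assumption \eqref{eq:assume}, we may apply Proposition~\ref{prop:step} with $s=i\Delta$ and $w=B^{i+1}$ for $i=0,\dots,J-1$. Together with Lemma~\ref{lem:range} this yields
\[
\kappa\ge\Phi(0,B)\ge(1+\varepsilon/4)^J\,\Phi(s_*,B^{J+1})\ge\tfrac14\kappa\log N ,
\]
which is false for $N>16$. So $B^J>\lfloor N^{\varepsilon/16}\rfloor$. Since $B=Q^{O(1)}$ and $J=O(\log Q)$, we obtain
\[
\log N=O\big((\log\log q)^2\big),
\]
which is the assertion of the theorem. \hfill\IEEEQED

\section{Conclusions}
Optimal distance and maximal recoverability place very different demands on the field. The first can be achieved over fields of linear size. We have shown that the second can require more than quasi-polynomial size, already with one parity per group and in every characteristic.

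Our bound does not match \eqref{eq:upper}, which for $g=h=r$ and fixed $a$ is $\exp(O(\sqrt n\log n))$. The main loss is the factor $B$ in Proposition~\ref{prop:step}. Replacing it with an absolute constant would give a lower bound $\exp(n^{c})$. The argument also says nothing when $r$, $h$ or the number of groups is bounded, and it does not cover array codes or nonlinear codes.

\appendix[Proof of Lemma~\ref{lem:conf}]
Puncture $a-1$ coordinates in each group. The result is an MR code with the same $r$, $h$ and $k$, and with one local check in each group. The local codes are MDS, so after scaling the coordinates each local check says that the symbols of its group sum to zero. Let $x_{j,i}\in\ff^h$, for $j\in[g]$ and $0\le i\le r$, be the columns of $h$ further checks that complete a parity-check matrix.

Suppose that $\sum_j(|S_j|-1)\le h$. A nontrivial relation among the vectors \eqref{eq:conf} is a nonzero word that sums to zero on every group and satisfies the global checks. It is therefore a nonzero codeword supported on the sets $S_j$. This is impossible, because these sets form a correctable erasure pattern.

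To pass to dimension $d$, choose sets $S_j$ in the last $\lceil h/r\rceil$ groups with $\sum(|S_j|-1)=h-d$. Take the quotient by the span of the corresponding differences, and discard these groups. The remaining $g-\lceil h/r\rceil=\lfloor k/r\rfloor$ groups satisfy the independence condition in dimension $d$. Keep $N$ of them, and $N+1$ points in each. \hfill\IEEEQED

\end{document}
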